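\documentclass[reqno,12pt]{amsart}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\qbi[3]{{{#1}\atopwithdelims[]{#2}}_{#3}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\bp}{\mathbf p}
\newcommand{\bw}{\mathbf w}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Algebraic independence of values of theta functions and $q$-series at algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be an algebraic number with $0<|q|<1$. We prove that the images under the Tate uniformization of $n$ algebraic numbers, multiplicatively independent modulo $q$, can be defined only over fields of transcendence degree at least $n/2$. Hence the values at rational points of the Jacobi theta function, of the Tschakaloff series, of the $q$-exponential and of the $q$-logarithm generate, in each case, a field of infinite transcendence degree. The proof rests on an inequality valid for all linear $q$-difference systems. This inequality also yields a $q$-analog of the Siegel--Shidlovskii theorem: outside finitely many $q$-orbits, every algebraic relation of bounded degree between values of solutions comes from a functional relation.
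\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec: intro}

Throughout, $q$ is an algebraic number with $0<|q|<1$. The arithmetic study of values of $q$-series goes back to Tschakaloff~\cite{Ts}, who considered
$$
T(x):=\sum_{n=0}^\infty q^{n(n-1)/2}x^n,
$$
the entire solution of $T(x)=1+xT(qx)$. Its closest relatives are the Jacobi theta function, the $q$-exponential and the $q$-logarithm:
$$
\vartheta(x):=\sum_{n\in\Z}q^{n(n-1)/2}x^n,\qquad E(x):=\prod_{n=0}^\infty(1-q^nx),\qquad L(x):=\sum_{n=0}^\infty\frac{q^nx}{1-q^nx}\,\cdot
$$
When $1/q$ is an integer, the values of $T$, $E$ and $L$ at nonzero rational points are irrational, apart from the obvious zeros and poles \cite{Ts,Be88,Bo}. Those of $T$ and $E$ are not even quadratic \cite{Be98,KRVZ}. An account of this subject can be found in \cite{Zu}. Transcendence is known when the value is tied to modular forms, thanks to Barr\'e-Sirieix, Diaz, Gramain and Philibert~\cite{BDGP} and to Nesterenko~\cite{Ne} (see also \cite{Ber97}). This happens at certain \emph{torsion points}, that is, points having a power in $q^{\Z}$. The numbers obtained in this way are all algebraic over a single field of transcendence degree three.

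Much more is known about the functions than about their values. Adamczewski, Bell, Delaygue and Jouhet~\cite{ABDJ} used congruences modulo cyclotomic polynomials to show that large families of $q$-series, such as
$$
f_r(q;x):=\sum_{n=0}^\infty\qbi{2n}{n}{q}^rx^n\qquad(r\geq2),
$$
are algebraically independent over $\C(x)$. Their work continues \cite{ABD}, where functional results of this kind are motivated by the search for algebraically independent numbers. Our goal here is to pass from $q$-series to their values.

Our first result gives fields of arbitrarily large transcendence degree.

\begin{thm}\label{thm: main}
Let $\alpha_1,\dots,\alpha_n$ be nonzero algebraic numbers such that $q,\alpha_1,\dots,\alpha_n$ are multiplicatively independent. Let $\cE$ be an elliptic curve given by a Weierstrass equation with complex coefficients, and let $\Phi:\C^*/q^{\Z}\to\cE(\C)$ be an isomorphism of complex Lie groups. Then the field generated by the coefficients of the equation and by the coordinates of $\Phi(\alpha_1),\dots,\Phi(\alpha_n)$ has transcendence degree at least $n/2$ over $\Q$.
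\end{thm}

For instance, set $s_j:=\sum_{m\geq1}m^jq^m/(1-q^m)$ and
$$
X(x):=\sum_{m\in\Z}\frac{q^mx}{(1-q^mx)^2}-2s_1 .
$$
Applied to Tate's model \cite[Theorem~V.1.1]{Si2}, the theorem says that at least $n/2$ of the numbers $s_3,s_5,X(\alpha_1),\dots,X(\alpha_n)$ are algebraically independent. It is a multiplicative counterpart of the elliptic Lindemann--Weierstrass theorem of Philippon~\cite{Ph} and W\"ustholz~\cite{Wu}. In that theorem the curve and the elliptic logarithms are algebraic, and the same bound $n/2$ appears in the absence of complex multiplication. For the four functions above we deduce the following.

\begin{cor}\label{cor: main}
Let $\alpha_1,\dots,\alpha_n$ be as in Theorem~\ref{thm: main}. Each of the sets
$$
\{\vartheta(\pm\alpha_i)\,:\,1\leq i\leq n\},\quad\{T(\pm\alpha_i^{\pm1})\,:\,1\leq i\leq n\},\quad\{E(\pm\alpha_i^{\pm1})\,:\,1\leq i\leq n\}
$$
contains at least $n/2-1$ algebraically independent numbers, and $\{L(\pm\alpha_i^{\pm1}):1\leq i\leq n\}$ contains at least $n/2-2$. In particular, the values of any one of $\vartheta$, $T$, $E$, $L$ at rational points generate a field of infinite transcendence degree.
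\end{cor}

Thus infinitely many of the numbers $\sum_{n\geq0}2^{-n^2}\alpha^n$, $\alpha\in\Q$, are algebraically independent. As far as we know, the last assertion of the corollary is new for each of the four functions and for every $q$.

Theorem~\ref{thm: main} uses the addition law of $\cE$, but the method behind it applies to every linear $q$-difference equation. We call a set $\alpha q^{\Z}$, $\alpha\in\C^*$, a \emph{$q$-orbit}.

\begin{defn}\label{def: H}
{\em We write $\cH_q$ for the set of meromorphic functions on $\C^*$ that satisfy an equation
$$
a_0(x)f(x)+a_1(x)f(qx)+\cdots+a_m(x)f(q^mx)=0,
$$
where $a_0,\dots,a_m\in\Qb[x]$ are not all zero.}
\end{defn}

A convergent power series satisfying such an equation extends to an element of $\cH_q$. So $\cH_q$ contains all convergent basic hypergeometric series with algebraic parameters. It also contains the constants and the elliptic functions on $\C^*/q^{\Z}$.

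For $E$-functions, the Siegel--Shidlovskii theorem, as refined by Beukers~\cite{Beu}, asserts that algebraic relations between values at a nonsingular algebraic point come from functional relations. This is false in $\cH_q$. Indeed, $s_3$, $s_5$ and $X(x)$ are algebraically independent over $\Qb(x)$ by \cite{Ne}, while $X(\alpha)$ is algebraic over $\Q(s_3,s_5)$ at every torsion point $\alpha\notin q^{\Z}$. Our second result shows that such accidents are confined to finitely many orbits once degrees are bounded.

\begin{thm}\label{thm: lifting}
Let $f_1,\dots,f_n$ be in $\cH_q$, and let $t$ be the transcendence degree over $\Qb(x)$ of the field generated by all the $f_i(q^jx)$. There is a constant $C$ such that, for all positive integers $d$ and $\delta$, the following holds for every nonzero algebraic $\alpha$ outside at most $Cd^{t+2}\delta^{t+1}$ $q$-orbits.

The $f_i$ are holomorphic at $\alpha$. If $P\in\Qb[Y_1,\dots,Y_n]$ has degree at most $\delta$, if $\alpha$ and the coefficients of $P$ lie in a number field of degree at most $d$, and if $P(f_1(\alpha),\dots,f_n(\alpha))=0$, then there exists $Q\in\Qb[x,Y_1,\dots,Y_n]$ such that
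$$
Q(x,f_1(x),\dots,f_n(x))=0\quad\text{and}\quad Q(\alpha,Y_1,\dots,Y_n)=P(Y_1,\dots,Y_n).
$$
\end{thm}

The example above shows that the number of excluded orbits has to grow with $d\delta$. We stress that nothing is assumed about the size of $q$, the shape of the equations, or the Taylor coefficients of the $f_i$. Earlier general results in this direction, such as those of Amou, Matala-aho and V\"a\"an\"anen~\cite{AMV}, bound from below the dimension of the space spanned by the values at one point. Theorem~\ref{thm: lifting} transfers the results of \cite{ABDJ} to values.

\begin{prop}\label{prop: apery}
Let $g_1,\dots,g_n$ be distinct elements of $\{f_r(q;x):r\geq2\}$, or distinct elements of the family $\mathcal F_q$ of \cite[Proposition~1.6]{ABDJ}, which contains the $q$-Ap\'ery series
$$
\sum_{m=0}^\infty\sum_{j=0}^m\qbi{m}{j}{q}^2\qbi{m+j}{j}{q}^2x^m .
$$
For all $d$ and $\delta$, the nonzero algebraic numbers $\alpha$ of degree at most $d$ such that $g_1(\alpha),\dots,g_n(\alpha)$ satisfy a nontrivial relation of degree at most $\delta$ over $\Q$ lie in finitely many $q$-orbits.
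\end{prop}

For linear relations the bound is explicit and does not depend on the size of the coefficients. Below, $h$ is the logarithmic Weil height. We say that a matrix of rational functions has \emph{degree at most $b$} if it is the quotient of a polynomial matrix by a polynomial, both of degree at most $b$.

\begin{prop}\label{prop: linear}
Let $k\subset\C$ be a number field containing $q$, and let $A\in\mathrm{GL}_n(k(x))$ be such that $A$ and $A^{-1}$ have degree at most $b\geq1$. Let $\bff$ be a solution of $\bff(qx)=A(x)\bff(x)$, meromorphic on $\C$, whose coordinates are linearly independent over $k(x)$. Then the coordinates of $\bff(\alpha)$ are linearly independent over $k$ for all $\alpha\in k^*$ outside at most
$$
82\,b\,n^4\,\frac{[k:\Q]\,h(q)}{\log(1/|q|)}
$$
$q$-orbits.
\end{prop}

For example, if $1/q$ is an integer, the numbers $1,L(\alpha),L'(\alpha),\dots,L^{(s-1)}(\alpha)$ are linearly independent over $\Q$ for all $\alpha\in\Q^*$ outside at most $82s(s+1)^4$ orbits.

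These results have clear limits. In Theorem~\ref{thm: main} one expects transcendence degree at least $n+1$. The excluded orbits in Theorem~\ref{thm: lifting} are counted but not located. Neither theorem proves the transcendence of a prescribed value.

Several of our tools are classical. Interpolation along many orbits is Schneider's method, used by Bundschuh and Waldschmidt~\cite{BW} for theta series taking algebraic values. Our zero estimate is a variant of Shidlovskii's lemma (compare \cite{Ber12}). The choice of an extremal submodule is borrowed from the theory of slopes, and the count of monomials comes from the Siegel--Shidlovskii method. The main point is to fix the orbits and let the number of interpolation points on each of them tend to infinity. Degrees in the transcendental quantities then stay bounded, so that no criterion for algebraic independence is needed.

Section~\ref{sec: notation} collects notation and two lemmas. In Section~\ref{sec: inequality} we prove the general inequality and derive Theorem~\ref{thm: lifting} and Propositions~\ref{prop: apery} and~\ref{prop: linear}. Theorem~\ref{thm: main} and its corollary are proved in Section~\ref{sec: proof}.

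\section{Background and notations}\label{sec: notation}

We regard $\Qb$ as a subfield of $\C$. We set $\ell:=\log(1/|q|)$ and $(\sigma f)(x):=f(qx)$. The letter $k$ stands for a number field containing $q$, and $\kappa:=[k:\Q]$.

{\it Heights}. For a nonzero vector $w$ with coordinates in $k$, the height $h(w)\geq 0$ is defined by
$$
\kappa\,h(w)=\sum_vn_v\log\|w\|_v .
$$
Here $v$ runs over the places of $k$, $n_v$ is the local degree, and $\|\cdot\|_v$ is the maximum norm. We omit the index for the place given by $k\subset\C$. We set $h(\alpha):=h((1,\alpha))$, so that $\ell\leq\kappa\,h(q)$. Norms and heights of linear forms and of vectors of polynomials are those of their vectors of coefficients. We use the Bombieri--Vaaler form of Siegel's lemma (\cite{BV}, \cite[Theorem~2.9.4]{BG}), combined with Hadamard's inequality.

\begin{lem}\label{lem: BV}
Let $V$ be a subspace of $k^m$ such that $V\otimes\Qb$ is the common kernel of nonzero linear forms $\lambda_1,\dots,\lambda_R$ with algebraic coefficients. Then $V$ has a basis whose heights add up to at most
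$$
h(\lambda_1)+\cdots+h(\lambda_R)+\frac R2\log m+c_km,
$$
where $c_k$ depends only on $k$.
\end{lem}

{\it Systems}. Any finitely many elements of $\cH_q$ are among the coordinates of a column vector $\bff$, meromorphic on $\C^*$, such that
\begin{equation}\label{eq: system}
\bff(qx)=A(x)\bff(x)
\end{equation}
for some number field $k$ and some invertible matrix $A$ over $k(x)$. To see this, take a direct sum of companion systems. We fix $b\geq1$ such that $A$ and $A^{-1}$ have degree at most $b$. Let $\Sigma$ be the union of the orbits of the nonzero poles of $A$ and $A^{-1}$. It consists of at most $2b$ orbits and is stable under conjugation over $k$.

A point $\alpha\in\Qb^*\setminus\Sigma$ is \emph{regular} if $\bff$ is holomorphic at $\alpha$. All points of its orbit are then regular. Two points are \emph{equivalent} if one of them is conjugate over $k$ to a point of the orbit of the other. Taking norms, we see that two distinct points of one orbit are never conjugate over $k$.

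{\it Growth}. The function $\theta(x):=E(x)E(q/x)$ has simple zeros at the points of $q^{\Z}$ and satisfies $\theta(qx)=-\theta(x)/x$.

\begin{lem}\label{lem: growth}
Let $\bff$ be a solution of \eqref{eq: system}. Its poles lie in finitely many orbits. There exist $a>0$ and a nonzero holomorphic function $\Theta$ on $\C^*$ such that $\Theta\bff$ is holomorphic on $\C^*$ and
$$
\log\|\Theta(x)\bff(x)\|\leq au^2+O(1+|u|),\qquad\text{where }u=\log|x|.
$$
If $\bff$ is meromorphic at $0$, then its nonzero poles lie in $\Sigma$ and one can take $a=b/(2\ell)$.
\end{lem}

\begin{proof}
Suppose first that $\mathbf h$ is holomorphic on $\C^*$ and that $\mathbf h(x)=C(x)\mathbf h(qx)$, where $C$ is an invertible rational matrix which is $O(|x|^c)$ at infinity, with $c\geq0$. Let $m(u)$ be the maximum of $\log\|\mathbf h\|$ on the circle $\log|x|=u$. For large $u$ we have $m(u)\leq m(u-\ell)+cu+O(1)$. Hence $m(u)\leq cu^2/(2\ell)+O(u)$ as $u\to+\infty$. The same argument with $C^{-1}$ gives $m(u)\leq O(u^2)$ as $u\to-\infty$.

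Along an orbit, the pole order of $\bff$ can change only at the finitely many poles of $A$ and $A^{-1}$. Moreover, there is a compact annulus meeting every orbit. So the poles of $\bff$ lie in finitely many orbits and have bounded order. We take for $\Theta$ a product of functions $\theta(x/\gamma)$ clearing these poles, and apply the above to $\mathbf h=\Theta\bff$.

If $\bff$ is meromorphic at $0$, write $A^{-1}=x^{-j}C/Q$ in lowest terms, where $j\geq0$, $Q(0)=1$, and $C$ is a polynomial matrix of degree at most $b$. Take $\Theta(x):=\prod_{i\geq0}Q(q^ix)$. Then $\mathbf h=\Theta\bff$ satisfies $\mathbf h(x)=x^{-j}C(x)\mathbf h(qx)$. It is holomorphic on a punctured neighborhood of $0$, hence on $\C^*$. We have $m(u)\leq O(|u|)$ as $u\to-\infty$, and we can take $c=b$.
\end{proof}

{\it Modules of functions}. Let $\cO$ be the ring of elements of $k(x)$ whose poles in $\C^*$ lie in $\Sigma$. It is a localization of $k[x]$, hence a principal ideal domain, and $\sigma\cO=\cO$. For regular $\beta$, evaluation at $\beta$ maps $\cO$ onto $k(\beta)$. Its kernel is a maximal ideal, which determines $\beta$ up to conjugation over $k$.

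For $D\geq1$, let $\bff^{[D]}$ be the column of all monomials of degree $D$ in the coordinates of $\bff$. It satisfies \eqref{eq: system} with $A$ replaced by its symmetric power $A^{[D]}$. Let $\Lambda_D$ be the $\cO$-module of functions generated by these monomials. A submodule $\Lambda$ of $\Lambda_D$ is free of finite rank, and we call it \emph{stable} if $\sigma\Lambda=\Lambda$. Since $A$ is invertible over $\cO$, the module $\Lambda_D$ itself is stable. For regular $\alpha$ we set
$$
\Lambda(\alpha):=\{g(\alpha)\,:\,g\in\Lambda\}\subset\C\qquad\text{and}\qquad\nu(\Lambda,\alpha):=\dim_k\Lambda(\alpha).
$$
The set $\Lambda(\alpha)$ is a finite-dimensional vector space over $k(\alpha)$. If $\Lambda$ is stable, then $\Lambda(q\alpha)=\Lambda(\alpha)$.

\section{A general inequality and applications}\label{sec: inequality}

All our results come from the next proposition. It bounds the number of orbits on which the space of values is smaller, by a fixed proportion, than the space of functions.

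\begin{prop}\label{prop: key}
Let $\bff$ be a nonzero solution of \eqref{eq: system} and let $a$ be as in Lemma~\ref{lem: growth}. Let $D\geq1$, let $r$ be the rank of $\Lambda_D$, and let $0<\varepsilon\leq1$. Suppose that $\alpha_1,\dots,\alpha_N$ are pairwise inequivalent regular points such that $\nu(\Lambda_D,\alpha_i)\leq(1-\varepsilon)r$ for all $i$. Then
$$
N\leq D\max\big\{b,\ 160\,a\,\kappa\,h(q)\,r\,\varepsilon^{-3}\big\}.
$$
\end{prop}

\begin{proof}
For a nonzero stable submodule $\Lambda$ of $\Lambda_D$, set
$$
\mu(\Lambda):=\frac1{\operatorname{rank}\Lambda}\sum_{i=1}^N\nu(\Lambda,\alpha_i).
$$
This quantity takes finitely many values. We fix $\Lambda$ for which it is minimal, and write $\mu:=\mu(\Lambda)$ and $\rho:=\operatorname{rank}\Lambda\leq r$. With $\tau:=\varepsilon N/2$, the hypothesis gives
\begin{equation}\label{eq: mu}
\mu\leq N-2\tau .
\end{equation}
Let $\bg=(g_1,\dots,g_\rho)^{\mathsf T}$ be a basis of $\Lambda$. After multiplying it by a unit of $\cO$, we have $\bg=S\bff^{[D]}$ for a matrix $S$ over $k[x]$. For a row vector $\bp\in k[x]^\rho$ we put $F_{\bp}:=\bp\bg\in\Lambda$.

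Let $K$ be a large integer. We call \emph{nodes} the $NK$ points $\alpha_iq^j$ with $1\leq i\leq N$ and $0\leq j<K$. No two of them are conjugate over $k$. Implied constants may depend on all the data above, but not on $K$.

\smallskip
{\it Step 1: a zero estimate}. We claim that there is a constant $c$ such that, if $\bp\neq0$ and $F_{\bp}$ vanishes at all nodes, then
\begin{equation}\label{eq: zero}
\deg\bp\geq\mu K-c .
\end{equation}

Write $F=F_{\bp}$. Let $M$ be the $k(x)$-span of all the $\sigma^jF$, $j\geq0$, and let $s\leq\rho$ be its dimension. Then $F,\sigma F,\dots,\sigma^{s-1}F$ is a basis of $M$, and $\sigma M=M$. So $\Lambda':=\Lambda\cap M$ is stable of rank $s$. Let $\Lambda''\subset\Lambda'$ be the $\cO$-module generated by this basis.

If $\beta=\alpha_iq^j$ with $0\leq j\leq K-\rho$, every element of $\Lambda''$ vanishes at $\beta$. Evaluation therefore maps $\Lambda'/\Lambda''$ onto $\Lambda'(\beta)=\Lambda'(\alpha_i)$. These quotients are killed by pairwise distinct maximal ideals of $\cO$. By the Chinese remainder theorem and the minimality of $\mu$,
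$$
\dim_k\Lambda'/\Lambda''\geq(K-\rho+1)\sum_{i=1}^N\nu(\Lambda',\alpha_i)\geq(K-\rho+1)s\mu .
$$

On the other hand, $\sigma^j\bg=C_j\bg$ for matrices $C_j$ over $\cO$. Choose a unit $\omega$ of $\cO$ and a constant $c_0$ such that, for all $j<\rho$, the entries of $\omega C_j$ are polynomials of degree at most $c_0$. In the basis $\bg$, the module $\Lambda''$ is generated by the $s$ rows $\bp(q^jx)\omega(x)C_j(x)$, $j<s$. Now $\Lambda'/\Lambda''$ is the torsion submodule of $\Lambda/\Lambda''$. By the theory of elementary divisors, its dimension over $k$ is at most the degree of any nonzero $s\times s$ minor of these rows, hence at most $s(\deg\bp+c_0)$. The two bounds give \eqref{eq: zero}.

\smallskip
{\it Step 2: construction of auxiliary functions}. Let $B:=\lceil(\mu+\tau)K\rceil$. By \eqref{eq: mu},
\begin{equation}\label{eq: B}
B\leq(N-\tau)K+1 .
\end{equation}
Let $V$ be the $k$-vector space of all $\bp$ of degree less than $B$ such that $F_{\bp}$ vanishes at all nodes.

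We first write down equations for $V$. Fix $\alpha=\alpha_i$ and a basis $(\omega_m)$ of $\Lambda_D(\alpha)$ over $k(\alpha)$. Write $\bff^{[D]}(\alpha)=\sum_m\omega_m\mathbf u_m$, where the $\mathbf u_m$ have coordinates in $k(\alpha)$. At the node $\beta=\alpha q^j$ we have
$$
\bg(\beta)=\sum_m\omega_m\bw_m,\qquad\text{where}\quad\bw_m:=S(\beta)\big(A(q^{j-1}\alpha)\cdots A(\alpha)\big)^{[D]}\mathbf u_m\in k(\alpha)^\rho .
$$
Hence $F_{\bp}(\beta)=0$ if and only if $\bp(\beta)\bw_m=0$ for all $m$. The rank of the family $(\bw_m)$ is the dimension of $\Lambda(\beta)$ over $k(\alpha)$. We keep a maximal independent subfamily and add the conjugates over $k$ of the corresponding equations. This gives $\nu(\Lambda,\alpha)$ linear forms in the coefficients of $\bp$. As $\beta$ runs over the nodes, we get $\rho\mu K$ forms whose common kernel is $V\otimes\Qb$. In particular
\begin{equation}\label{eq: dimV}
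\dim_kV\geq\rho B-\rho\mu K\geq\rho\tau K .
\end{equation}

Replacing $A$ by its polynomial numerator only multiplies $\bw_m$ by a nonzero scalar. Bounding the norms of the factors at each place, and using $h(q^e\alpha)\leq e\,h(q)+h(\alpha)$, we find
$$
h(\bw_m)\leq bD\,h(q)\,j^2/2+O(K).
$$
The form $\bp\mapsto\bp(\beta)\bw_m$ has height $(B-1)h(\beta)+h(\bw_m)$, which is at most
$$
h(q)\big(NKj+bDj^2/2\big)+O(K).
$$
There are $\rho\mu$ forms for each $j<K$. By Lemma~\ref{lem: BV}, $V$ has a basis $v_1,v_2,\dots$, which we order by increasing height, such that
\begin{equation}\label{eq: total}
\sum_ih(v_i)\leq\rho\mu\,h(q)\Big(\frac N2+\frac{bD}6\Big)K^3+O(K^2).
\end{equation}

Let $m$ be the number of integers in $[\mu K-c,B)$, so that $m\leq\tau K+O(1)$. By \eqref{eq: zero}, the nonzero elements of $V$ have at most $m$ different degrees. Polynomial vectors whose leading coefficient vectors are independent over $k$ are independent over $k(x)$. Filtering by the degree, we see that a subspace of $V$ whose span over $k(x)$ has dimension $s$ has dimension at most $sm$ over $k$. With \eqref{eq: dimV}, this gives $m\geq\tau K$. It also shows that $v_1,\dots,v_{(s-1)m+1}$ have rank at least $s$ over $k(x)$, for $1\leq s\leq\rho$. So we can choose $\bp_1,\dots,\bp_\rho$ among the $v_i$, independent over $k(x)$, with $h(\bp_s)\leq h(v_{(s-1)m+1})$.

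By \eqref{eq: dimV}, each of the $\rho$ intervals $((s-1)m,sm]$ contains at least $\tau K-O(1)$ indices of the basis. Thus \eqref{eq: total} yields
\begin{equation}\label{eq: heights}
\sum_{s=1}^\rho h(\bp_s)\leq\frac{\rho\mu\,h(q)}{\tau}\Big(\frac N2+\frac{bD}6\Big)K^2+O(K).
\end{equation}

\smallskip
{\it Step 3: the auxiliary functions are small}. Let $\Pi(x):=\prod_\beta(x-\beta)$, the product being over the nodes, and let $\Theta$ be as in Lemma~\ref{lem: growth}. The functions $\Theta^DF_{\bp_s}/\Pi$ are holomorphic and nonzero on $\C^*$. So
$$
\psi:=\max_{1\leq s\leq\rho}\log\frac{|\Theta^DF_{\bp_s}|}{\|\bp_s\|\,|\Pi|}
$$
is subharmonic, and its mean value $\overline\psi(u)$ on the circle $\log|x|=u$ is a convex function of $u$. On this circle we have $\log\|\Theta^D\bg\|\leq aDu^2+O(1+|u|)$, and the mean value of $\log|\Pi|$ is $\sum_\beta\max(u,\log|\beta|)$. This sum is at least $NKu$, and also at least $\sum_\beta\log|\beta|=-N\ell K^2/2+O(K)$. Using \eqref{eq: B}, we obtain for $u>0$
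\begin{align*}
\overline\psi(u)&\leq-\tau Ku+aDu^2+O(u+K),\\
\overline\psi(-u)&\leq N\ell K^2/2+aDu^2+O(u+K).
\end{align*}
We take $u=\tau K/(4aD)$. By convexity,
\begin{equation}\label{eq: small}
\overline\psi(0)\leq\Big(\frac{N\ell}4-\frac{\tau^2}{16aD}\Big)K^2+O(K).
\end{equation}

\smallskip
{\it Step 4: conclusion}. The determinant $\Delta\in k[x]$ of $\bp_1,\dots,\bp_\rho$ is nonzero. Let $\gamma$ be its leading coefficient. By Cramer's rule, $\Delta g_1=\sum_s\Delta_sF_{\bp_s}$, where $\Delta_s$ is a cofactor formed from the rows other than $\bp_s$. On the unit circle we have $|\Pi|\leq\prod_\beta(1+|\beta|)=O(1)$, and hence
$$
\log|\Delta|+\log|\Theta^Dg_1|\leq\psi+\sum_s\log\|\bp_s\|+O(\log K).
$$
We take mean values. That of $\log|\Delta|$ is at least $\log|\gamma|$ by Jensen's formula, and that of $\log|\Theta^Dg_1|$ is a finite constant. Therefore
\begin{equation}\label{eq: upper}
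\log|\gamma|-\sum_s\log\|\bp_s\|\leq\overline\psi(0)+O(\log K).
\end{equation}

For a place $v$ of $k$, let $\eta_v:=\log|\gamma|_v-\sum_s\log\|\bp_s\|_v$. We have $\eta_v\leq0$ at the finite places and $\eta_v\leq O(\log K)$ at the infinite ones. By the product formula, $\sum_vn_v\eta_v=-\kappa\sum_sh(\bp_s)$. So the left-hand side of \eqref{eq: upper} is at least $-\kappa\sum_sh(\bp_s)-O(\log K)$. We insert \eqref{eq: heights} and \eqref{eq: small}, divide by $K^2$, and let $K$ tend to infinity:
$$
\frac{\tau^2}{16aD}\leq\frac{N\ell}4+\frac{\kappa\rho\mu\,h(q)}\tau\Big(\frac N2+\frac{bD}6\Big).
$$
Since $\tau\leq N/2$, $\ell\leq\kappa h(q)$ and $\rho\mu\leq rN$, this implies $\tau^3\leq10\,aD\,\kappa h(q)\,rN(N+bD)$. In other words,
$$
\varepsilon^3N^2\leq80\,a\,\kappa\,h(q)\,rD\,(N+bD).
$$
If $N>bD$, then $N+bD<2N$ and the proposition follows.
\end{proof}

The case $D=1$ gives the explicit bound for linear relations.

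\begin{proof}[Proof of Proposition~\ref{prop: linear}]
By Lemma~\ref{lem: growth}, all points of $k^*\setminus\Sigma$ are regular and we can take $a=b/(2\ell)$. The module $\Lambda_1$ has rank $n$. If the coordinates of $\bff(\alpha)$ are dependent over $k$, then $\nu(\Lambda_1,\alpha)\leq n-1$. Points of $k^*$ in distinct orbits are inequivalent. Proposition~\ref{prop: key} with $\varepsilon=1/n$ bounds the number of such orbits by $80\,bn^4\kappa h(q)/\ell$. It remains to add the at most $2b$ orbits of $\Sigma$.
\end{proof}

For algebraic relations we let $D$ grow. A single relation then accounts for almost all monomials of degree $D$.

\begin{proof}[Proof of Theorem~\ref{thm: lifting}]
We complete $f_1,\dots,f_n$ into a solution $\bff=(f_0,\dots,f_m)^{\mathsf T}$ of a system \eqref{eq: system}, where $f_0=1$ and the new coordinates are among the $f_i(q^jx)$. Let $J\subset\Qb[x][Y_0,\dots,Y_m]$ be the ideal generated by the relations between $f_0,\dots,f_m$ that are homogeneous in the $Y_i$. The quotient $R$ is a graded domain. Let $R'$ be the subring generated by $x,Y_0,\dots,Y_n$. For $\alpha\in\Qb$, set $R_\alpha:=R/(x-\alpha)R$ and $R'_\alpha:=R'/(x-\alpha)R'$.

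The part of degree $D$ of $R$ is finitely generated and torsion-free over $\Qb[x]$. It is thus free, say of rank $H(D)$, and the part of degree $D$ of $R_\alpha$ has dimension $H(D)$ for every $\alpha$. For large $D$, the Hilbert function $H(D)$ is a polynomial of degree $t$. Hence there is an integer $c\geq1$ such that
\begin{equation}\label{eq: hilbert}
H(D)-H(D-\delta)\leq\frac{c\,\delta}D\,H(D)\qquad\text{whenever }D\geq2\delta .
\end{equation}
We enlarge $k$ so that $J$ has a finite set of homogeneous generators defined over $k$. Then $\Lambda_D$ has rank $H(D)$.

A meromorphic function on $\C^*$ that is algebraic over $\Qb(x)$ has finitely many poles and polynomial growth at $0$ and $\infty$. It is therefore rational, and so belongs to $\Qb(x)$. It follows that the fraction fields of $R$ and $R'$ are regular extensions of $\Qb(x)$. By the Bertini--Noether theorem \cite[9.7.7]{EGA}, $R_\alpha$ and $R'_\alpha$ are domains for all but finitely many $\alpha$. The image of the dominant morphism $\operatorname{Spec}R\to\operatorname{Spec}R'$ contains a nonempty open set, and this open set meets all but finitely many fibers $\operatorname{Spec}R'_\alpha$. So there is a finite set $Z$ such that, for $\alpha\notin Z$, the ring $R_\alpha$ is a domain and the map $R'_\alpha\to R_\alpha$ is injective.

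Fix $d$ and $\delta$, and let $D:=2cd\delta$. Call a regular point $\alpha\notin Z$ \emph{exceptional} if some $P$ as in the statement vanishes at $(f_1(\alpha),\dots,f_n(\alpha))$ and admits no lifting $Q$. In that case
$$
P^*:=Y_0^\delta P(Y_1/Y_0,\dots,Y_n/Y_0)
$$
is nonzero in $R'_\alpha$, since otherwise setting $Y_0=1$ would produce a lifting. It is then nonzero in the domain $R_\alpha$. So the part of degree $D$ of $R_\alpha/(P^*)$ has dimension $H(D)-H(D-\delta)$.

Let $k'$ be the field generated over $k$ by $\alpha$ and the coefficients of $P$. We have $[k':k]\leq d$, and the ring $R_\alpha/(P^*)$ is defined over $k'$. Thus the coordinates of $\bff^{[D]}(\alpha)$ span a space of dimension at most $H(D)-H(D-\delta)$ over $k'$. This space contains $\Lambda_D(\alpha)$, and \eqref{eq: hilbert} gives
$$
\nu(\Lambda_D,\alpha)\leq d\big(H(D)-H(D-\delta)\big)\leq H(D)/2 .
$$
By Proposition~\ref{prop: key} with $\varepsilon=1/2$, the exceptional points fall into $O(DH(D))=O((d\delta)^{t+1})$ equivalence classes, with a constant independent of $d$ and $\delta$. Each of these classes is a union of at most $d$ orbits. Finally, we also exclude $\Sigma$ and the finitely many orbits that meet $Z$ or contain a pole of $\bff$.
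\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: apery}]
Since $|q|<1$, the $q$-binomial coefficients are uniformly bounded, so the series converge for $|x|<1$. Their coefficients are $q$-proper hypergeometric terms or single sums of such terms. By \cite{WZ}, they satisfy nontrivial linear recurrences in the index $m$ whose coefficients are polynomials in $q$ and $q^m$. After removing any common factor depending only on $q$, such a recurrence stays nontrivial at our value of $q$. It translates into a linear $q$-difference equation with a polynomial right-hand side, so each $g_i$ extends to an element of $\cH_q$. The $g_i$ are algebraically independent over $\C(x)$ by \cite[Theorem~1.3 and Proposition~1.6]{ABDJ}. In Theorem~\ref{thm: lifting} we then have $Q=0$, and so $P=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}\label{sec: proof}

The addition law provides relations on about $M^n$ orbits, of degree only $O(M^2)$ in the generators of the field. We feed these relations into Proposition~\ref{prop: key}, treating the generators as constant functions.

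\begin{proof}[Proof of Theorem~\ref{thm: main}]
Let $k:=\Q(q,\alpha_1,\dots,\alpha_n)$ and $P_i:=\Phi(\alpha_i)$. These points are independent over $\Z$ in $\cE(\C)$. Let $\xi$ be the list formed by the coefficients of the Weierstrass equation and the coordinates of $P_1,\dots,P_n$. Let $t$ be the transcendence degree of $\Q(\xi)$. For $j\geq0$, let $R_j\subset\C$ be the $k$-vector space of values at $\xi$ of the polynomials over $k$ of degree at most $j$. For large $j$, the dimension $H(j)$ of $R_j$ is a polynomial in $j$ of degree $t$.

Let $\wp(x)$ be the first coordinate of $\Phi(x)$. It is a nonconstant meromorphic function on $\C^*$, invariant under $\sigma$, whose poles are the points of $q^{\Z}$. For $\mathbf m\in\{1,\dots,M\}^n$, set $\alpha^{\mathbf m}:=\alpha_1^{m_1}\cdots\alpha_n^{m_n}$. These $M^n$ elements of $k$ lie in distinct orbits, none of which is $q^{\Z}$.

We claim that there is an integer $c\geq1$, independent of $M$ and $\mathbf m$, such that
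\begin{equation}\label{eq: degree}
\wp(\alpha^{\mathbf m})=u_{\mathbf m}/v_{\mathbf m},\qquad\text{with }u_{\mathbf m},v_{\mathbf m}\in R_{cM^2}\text{ and }v_{\mathbf m}\neq0 .
\end{equation}
Indeed, the division polynomials \cite[Exercise~3.7]{Si1} express the coordinates of $m_iP_i$ as quotients of elements of $R_{O(M^2)}$. By independence, $m_1P_1+\cdots+m_{i-1}P_{i-1}\neq\pm m_iP_i$. So $\Phi(\alpha^{\mathbf m})=m_1P_1+\cdots+m_nP_n$ is obtained from these points by $n-1$ applications of the chord formula. Each application multiplies the degree bound by an absolute constant, which proves \eqref{eq: degree}.

Choose an integer $c'\geq1$ such that $(1+c/c')^t<3/2$, and let $j:=c'M^2$. For large $M$ we have
$$
H(j+cM^2)\leq\tfrac32H(j).
$$
Let $(\omega_s)$ be a basis of $R_j$ over $k$, and let $\bff$ be the vector whose coordinates are the $2H(j)$ functions $\omega_s$ and $\omega_s\wp$. It satisfies \eqref{eq: system} with $A$ the identity matrix, so that $\Sigma$ is empty and we can take $b=1$. The function $\Theta$ and the constant $a$ given by Lemma~\ref{lem: growth} for $(1,\wp)$ also serve for $\bff$. In particular, $a$ does not depend on $M$.

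The $\omega_s$ are linearly independent over $k$, hence over $k(x)$, and $\wp$ is not a rational function. So $\Lambda_1$ has rank $r=2H(j)$. By \eqref{eq: degree},
$$
v_{\mathbf m}\,\Lambda_1(\alpha^{\mathbf m})=v_{\mathbf m}R_j+u_{\mathbf m}R_j\subset R_{j+cM^2},
$$
and therefore $\nu(\Lambda_1,\alpha^{\mathbf m})\leq\frac32H(j)=\frac34r$. The points $\alpha^{\mathbf m}$ are regular and pairwise inequivalent. Proposition~\ref{prop: key} with $D=1$ and $\varepsilon=1/4$ now gives
$$
M^n\leq\max\big\{1,\ 160\cdot4^3\,a\,\kappa\,h(q)\cdot2H(c'M^2)\big\}=O(M^{2t}),
$$
with a constant independent of $M$. Letting $M$ tend to infinity, we get $n\leq2t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: main}]
Let $F\subset\C$ be the algebraic closure of the field generated by the $j$-invariant of $\C^*/q^{\Z}$. It has transcendence degree at most one. Choose a short Weierstrass model $\cE$ over $F$ and an isomorphism $\Phi=(\wp,\wp_1)$. The function
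$$
\phi(x):=\frac{\theta(-x)^2}{\theta(x)^2}
$$
is invariant under $\sigma$. Modulo $q^{\Z}$, it has just a double zero at $-1$ and a double pole at $1$. Hence $\phi=\gamma\,(\wp-\wp(-1))$ for some $\gamma\in\C^*$. The points $\Phi(-1)$ and $\Phi(\pm q^{1/2})$ have order two, so they are defined over $F$. Evaluating $\phi(x)\phi(-x)=1$ at $q^{1/2}$ shows that $\gamma\in F$. The coordinates of $\Phi(\alpha_i)$ are thus algebraic over $F(\phi(\alpha_i))$. By Theorem~\ref{thm: main}, at least $n/2-1$ of the numbers $\phi(\alpha_i)$ are algebraically independent.

The Jacobi triple product and the functional equations of $T$ and $E$ give
$$
\phi(x)=\frac{\vartheta(x)^2}{\vartheta(-x)^2},\qquad\vartheta(x)=T(x)+xT(1/x)-x-1,\qquad\theta(x)=\frac{x}{x-1}\,E(x)E(1/x).
$$
So $\phi(\alpha_i)$ lies in the field generated over $\Qb$ by any one of the first three sets of the corollary. This proves the assertions about $\vartheta$, $T$ and $E$.

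For $L$, note that
$$
\frac{x\theta'(x)}{\theta(x)}=L(1/x)-L(x)-\frac1{x-1}\,\cdot
$$
Thus the value at $\alpha_i$ of $x\phi'/\phi$ lies in the field generated over $\Qb$ by the four numbers $L(\pm\alpha_i^{\pm1})$. The derivation $x\,d/dx$ is invariant under translation, so $x\wp'=\lambda\wp_1$ for some $\lambda\in\C^*$. Hence $x\phi'/\phi=\lambda\wp_1/(\wp-\wp(-1))$ is a nonconstant rational function on $\cE$, defined over $F(\lambda)$. The coordinates of $\Phi(\alpha_i)$ are algebraic over the field generated over $F(\lambda)$ by its value at $\alpha_i$. As $F(\lambda)$ has transcendence degree at most two, Theorem~\ref{thm: main} gives the bound $n/2-2$.

Finally, after removing at most one prime, the prime numbers together with $q$ are multiplicatively independent. Taking the $\alpha_i$ among them, with $n$ arbitrarily large, proves the last assertion.
\end{proof}

\begin{thebibliography}{99}

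\bibitem{ABD}\textsc{B. Adamczewski, J. P. Bell, and \'E. Delaygue}, \textit{Algebraic independence of $G$-functions and congruences ``\`a la Lucas''}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 52} (2019), 515--559.

\bibitem{ABDJ}\textsc{B. Adamczewski, J. P. Bell, \'E. Delaygue, and F. Jouhet}, \textit{Congruences modulo cyclotomic polynomials and algebraic independence for $q$-series}, S\'em. Lothar. Combin. {\bf 78B} (2017).

\bibitem{AMV}\textsc{M. Amou, T. Matala-aho, and K. V\"a\"an\"anen}, \textit{On Siegel--Shidlovskii's theory for $q$-difference equations}, Acta Arith. {\bf 127} (2007), 309--335.

\bibitem{BDGP}\textsc{K. Barr\'e-Sirieix, G. Diaz, F. Gramain, and G. Philibert}, \textit{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. {\bf 124} (1996), 1--9.

\bibitem{Ber97}\textsc{D. Bertrand}, \textit{Theta functions and transcendence}, Ramanujan J. {\bf 1} (1997), 339--350.

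\bibitem{Ber12}\textsc{D. Bertrand}, \textit{Multiplicity and vanishing lemmas for differential and $q$-difference equations in the Siegel--Shidlovsky theory}, J. Math. Sci. {\bf 180} (2012), 542--549.

\bibitem{Beu}\textsc{F. Beukers}, \textit{A refined version of the Siegel--Shidlovskii theorem}, Ann. of Math. {\bf 163} (2006), 369--379.

\bibitem{Be88}\textsc{J.-P. B\'ezivin}, \textit{Ind\'ependance lin\'eaire des valeurs des solutions transcendantes de certaines \'equations fonctionnelles}, Manuscripta Math. {\bf 61} (1988), 103--129.

\bibitem{Be98}\textsc{J.-P. B\'ezivin}, \textit{Sur les propri\'et\'es arithm\'etiques d'une fonction enti\`ere}, Math. Nachr. {\bf 190} (1998), 31--42.

\bibitem{BG}\textsc{E. Bombieri and W. Gubler}, \textit{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem{BV}\textsc{E. Bombieri and J. Vaaler}, \textit{On Siegel's lemma}, Invent. Math. {\bf 73} (1983), 11--32.

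\bibitem{Bo}\textsc{P. B. Borwein}, \textit{On the irrationality of $\sum(1/(q^n+r))$}, J. Number Theory {\bf 37} (1991), 253--259.

\bibitem{BW}\textsc{P. Bundschuh and M. Waldschmidt}, \textit{Irrationality results for theta functions by Gel'fond--Schneider's method}, Acta Arith. {\bf 53} (1989), 289--307.

\bibitem{EGA}\textsc{A. Grothendieck}, \textit{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES {\bf 28} (1966).

\bibitem{KRVZ}\textsc{C. Krattenthaler, I. Rochev, K. V\"a\"an\"anen, and W. Zudilin}, \textit{On the non-quadraticity of values of the $q$-exponential function and related $q$-series}, Acta Arith. {\bf 136} (2009), 243--269.

\bibitem{Ne}\textsc{Yu. V. Nesterenko}, \textit{Modular functions and transcendence questions}, Sb. Math. {\bf 187} (1996), 1319--1348.

\bibitem{Ph}\textsc{P. Philippon}, \textit{Vari\'et\'es ab\'eliennes et ind\'ependance alg\'ebrique II}, Invent. Math. {\bf 72} (1983), 389--405.

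\bibitem{Si1}\textsc{J. H. Silverman}, \textit{The arithmetic of elliptic curves}, 2nd ed., Springer, 2009.

\bibitem{Si2}\textsc{J. H. Silverman}, \textit{Advanced topics in the arithmetic of elliptic curves}, Springer, 1994.

\bibitem{Ts}\textsc{L. Tschakaloff}, \textit{Arithmetische Eigenschaften der unendlichen Reihe $\sum_{\nu=0}^\infty x^\nu a^{-\nu(\nu-1)/2}$}, Math. Ann. {\bf 80} (1921), 62--74.

\bibitem{WZ}\textsc{H. S. Wilf and D. Zeilberger}, \textit{An algorithmic proof theory for hypergeometric (ordinary and ``$q$'') multisum/integral identities}, Invent. Math. {\bf 108} (1992), 575--633.

\bibitem{Wu}\textsc{G. W\"ustholz}, \textit{\"Uber das Abelsche Analogon des Lindemannschen Satzes I}, Invent. Math. {\bf 72} (1983), 363--388.

\bibitem{Zu}\textsc{W. Zudilin}, \textit{On the irrationality of generalized $q$-logarithm}, Res. Number Theory {\bf 2} (2016), arXiv:1601.02688.

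\end{thebibliography}
\end{document}
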